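\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\BK}{\operatorname{BK}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\C}{\mathbb C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[On the Yau--Yang conjecture]{On the Yau--Yang conjecture for K\"ahler manifolds with nonnegative bisectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C55; Secondary 32U05, 32W20, 53E30}

\begin{document}

\begin{abstract}
We show that every complete K\"ahler $n$-manifold with nonnegative bisectional curvature satisfies $\int\Ric^n<\infty$. When the bisectional curvature is positive, we use a K\"ahler--Ricci flow from a recent preprint of OpenAI to prove the Yau--Yang conjecture in every degree: $R^{2k-2n}\int_{B(o,R)}\Ric^k\wedge\omega^{n-k}$ is bounded for $1\le k\le n$. For $k<n$ it tends to zero unless the volume growth is maximal. For $k\geq2$ no bound can depend on the dimension alone.
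\end{abstract}

\maketitle

\section{Introduction}

Cohn-Vossen \cite{CV} showed that a complete noncompact surface of nonnegative curvature has total curvature at most $2\pi$. Yau \cite{Yau} asked for analogues in higher dimensions, and Yang \cite{Yang} proposed a K\"ahler version. For a complete connected K\"ahler manifold $(X^n,\omega)$ with Ricci form $\Ric$ and base point $o$, put
\[
I_k(R)=R^{2k-2n}\int_{B(o,R)}\Ric^k\wedge\omega^{n-k},\qquad 1\le k\le n.
\]
As in \cite{DPS2}, the \emph{Yau--Yang conjecture} is the assertion that every $I_k$ is bounded when the holomorphic bisectional curvature $\BK$ is nonnegative. Positive Ricci curvature is not enough, by examples of Liu and Zhu \cite{LZ}.

For $k=1$ and nonnegative sectional curvature the bound is due to Petrunin \cite{Pet}; see also the recent work \cite{JL} on this degree. For $k=n$, Liu \cite{Liu3} treated maximal volume growth. Datar, Pingali and Seshadri treated positive sectional curvature in \cite{DPS1,DPS2}, and then $\BK>0$ in \cite{DPS3}. We know of no earlier result for $1<k<n$ without extra hypotheses such as symmetry or growth conditions.

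Our first theorem settles the top degree under the hypothesis of the conjecture.

\begin{theorem}\label{thm:top}
If $(X^n,\omega)$ is a complete K\"ahler manifold with $\BK\geq0$, then $\int_X\Ric^n<\infty$.
\end{theorem}

Applying it to the universal cover, as is done in \cite{DPS3} for $\BK>0$, gives the following.

\begin{corollary}
A complete K\"ahler manifold with $\BK\ge0$ whose Ricci form is positive at one point has finite fundamental group.
\end{corollary}

Our second theorem covers all degrees.

\begin{theorem}\label{thm:all}
Let $(X^n,\omega)$ be a complete noncompact K\"ahler manifold with $\BK>0$. Then $\sup_R I_k(R)<\infty$ for $1\le k\le n$. If $X$ does not have maximal volume growth, then $I_k(R)\to0$ as $R\to\infty$ for every $k<n$.
\end{theorem}

The proof uses a flow. Call a smooth solution $(\omega_t)_{0\le t<\infty}$ of $\partial_t\omega_t=-\Ric(\omega_t)$, $\omega_0=\omega$, \emph{admissible} if
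\begin{enumerate}
\item[(i)] each $\omega_t$ has nonnegative bisectional curvature;
\item[(ii)] for each $T$, the mean of $\rho_T=\log(\omega^n/\omega_T^n)$ over the ball $B(o,R)$ of $(X,\omega)$ is at most $C_TR$ for $R\geq1$.
\end{enumerate}
Neither completeness of $\omega_t$ nor a curvature bound is required.

\begin{theorem}\label{thm:crit}
Let $(X^n,\omega)$ be complete with $\BK\ge0$. Suppose that each noncompact, nonflat de Rham factor of its universal cover carries an admissible flow. Then $\sup_RI_k(R)<\infty$ for $1\le k\le n$.
\end{theorem}

For $\BK>0$, an admissible flow is constructed in OpenAI's preprint \cite{O} on the uniformisation conjecture; see Theorem \ref{thm:flow}. We quote that construction without verifying it, and only Theorem \ref{thm:all} depends on it. We do not prove the whole conjecture. When $k<n$ and the bisectional curvature has zeros, Theorem \ref{thm:crit} only reduces it to the existence of an admissible flow.

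Unlike Cohn-Vossen's bound, ours must depend on the metric.

\begin{proposition}\label{prop:ex}
For all $\lambda_1,\dots,\lambda_n>0$ there is a complete K\"ahler metric on $\C^n$ with nonnegative sectional curvature and
\[
\int_{\C^n}\Ric^n=(2\pi)^n\frac{(\lambda_1+\dots+\lambda_n)^n}{\lambda_1\cdots\lambda_n}.
\]
Hence for $2\le k\le n$ there is no bound for $\limsup_{R\to\infty} I_k(R)$ in terms of $n$.
\end{proposition}

Theorem \ref{thm:top} follows the plan of \cite{DPS1,DPS2}, which builds on Chen--Zhu \cite{CZ}: an $L^2$ canonical section compares $\Ric$ with a Lipschitz weight of finite Monge--Amp\`ere mass. In \cite{DPS1,DPS3} the weight solves a Monge--Amp\`ere equation, and its gradient estimate uses $\BK>0$. We take an envelope instead, for which $\BK\geq0$ suffices.

For the lower degrees we consider the time average $\theta_T=(\omega-\omega_T)/T$ of the Ricci forms of the flow. A variant of Liu's three circle theorem \cite{Liu1} gives $\theta_T\geq\omega/2T$ on a ball of radius comparable to $\sqrt T$. The weight bounds $\int(\Ric+\theta_T)^n$ independently of $T$. Expanding the power bounds all the $I_k$ at once.

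\section{Preliminaries and background}

We write $\omega=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$, with Riemannian metric $2\operatorname{Re}(g_{i\bar j}dz^i\otimes d\bar z^j)$. We set $dd^c=\sqrt{-1}\partial\bar\partial$, $\Delta=\tr_\omega dd^c$, $r=d(o,\cdot)$ and $V(x)=\operatorname{Vol}B(x,1)$. Distances and norms refer to $\omega$, and psh means plurisubharmonic. Products of continuous psh functions are taken in the sense of Bedford--Taylor \cite{BT}; they are weakly continuous under locally uniform convergence.

Throughout, $X$ is complete with $\BK\geq0$. By \cite{LW} and Calabi's trick,
\begin{equation}\label{eq:comp}
\Delta r^2\le2n,\qquad (dd^c\log r)(e,\bar e)\le0
\end{equation}
in the barrier sense, where $e$ is the unit $(1,0)$-vector in the radial direction. Busemann functions are psh \cite{Wu}. A nonnegative subharmonic function is bounded on $B(x,R)$ by $C(n)$ times its mean over $B(x,2R)$ \cite{LS}. Bishop--Gromov comparison gives $V(x)\le(1+d(x,y))^{2n}V(y)$.

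Let $P_t$ be the heat semigroup. If $f$ is $1$-Lipschitz, so is $P_tf$, and $|P_tf-f|\le C(n)\sqrt t$.

\begin{theorem}[Ni--Tam {\cite[Theorem 3.1]{NT}}]\label{thm:NT}
Let $X$ be noncompact and let $v$ be continuous and psh with $|v|\le C(1+r)$. For small $t>0$, the function $P_tv$ is smooth and psh, and the kernel of $dd^cP_tv$ is a parallel subbundle of $T^{1,0}X$.
\end{theorem}

The next lemma is a standard consequence of the $L^2$ estimate on complete K\"ahler manifolds \cite[Th\'eor\`eme 5.1]{De}. One adds a cut-off logarithmic pole to the weight at a point where the Lelong number vanishes, and uses $\Ric\geq0$ in the case of functions.

\begin{lemma}\label{lem:L2}
Let $\psi$ be psh with $dd^c\psi\geq\kappa\omega$ for a continuous function $\kappa>0$. For large $q$ there are a nonzero holomorphic $n$-form $s$ and a nonconstant holomorphic function $f$ with $\int_X(|s|^2+|f|^2)e^{-q\psi}\omega^n<\infty$.
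\end{lemma}

The following two results are needed only for Theorem \ref{thm:all}.

\begin{theorem}[OpenAI \cite{O}]\label{thm:flow}
A complete noncompact K\"ahler manifold with $\BK>0$ carries an admissible flow.
\end{theorem}

The flow and property (ii) are given by the theorem ``Localized flow'' in \cite[Section 3]{O}. Property (i) says that $|\xi|^2_{\omega_t}$ is psh on $T^*X$. It is the spatial part of the joint positivity in space and logarithmic time proved there by means of holomorphic discs.

\begin{theorem}[Liu {\cite[Theorem 2]{Liu2}}]\label{thm:Liu}
Suppose that the universal cover of $X$ is not a product. If $X$ has a nonconstant holomorphic function of polynomial growth, then $X$ has maximal volume growth.
\end{theorem}

Call $X$ \emph{irreducible} if it is not flat and $T^{1,0}X$ has no proper nonzero parallel subbundle. This holds if $\BK>0$. Since $\BK\geq0$, nonflatness implies $\Ric\not\equiv0$.

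\begin{lemma}\label{lem:red}
It suffices to prove Theorem \ref{thm:top} for noncompact irreducible $X$, and Theorem \ref{thm:crit} for noncompact irreducible $X$ carrying an admissible flow.
\end{lemma}

\begin{proof}
The $I_k$ are bounded for $R\le1$. For $R\geq1$, their boundedness is equivalent to that of $J(R)=\int_{B(o,R)}(\Ric+R^{-2}\omega)^n$. Neither $J$ nor $\int\Ric^n$ decreases on passing to the universal cover. For a product, each is at most a constant times the product of the same quantities for the factors. Both are bounded for flat and for compact factors. The remaining de Rham factors are noncompact and irreducible.
\end{proof}

\section{Proof of Theorem \ref{thm:top}}\label{sec:top}

In this section $X$ is noncompact. We first show that envelopes preserve Lipschitz bounds. The tool is sup-convolution, which plays the role of B\l ocki's gradient estimate \cite{Bl} in \cite{DPS1,DPS3}.

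\begin{lemma}\label{lem:env}
Let $f\geq0$ be $1$-Lipschitz, and let $u$ be the supremum of all continuous psh functions $v\le f$. Then $u$ is nonnegative, $1$-Lipschitz and psh, and $(dd^cu)^n=0$ on $\{u<f\}$.
\end{lemma}

\begin{proof}
We may restrict to competitors $v\geq0$. By Theorem \ref{thm:NT}, such a $v$ is the pointwise limit of the smooth competitors $P_tv-C\sqrt t$. So $u$ is the supremum of the smooth competitors. For one of these and $L>1$, set
\[
v^L(x)=\max_y\{v(y)-L\,d(x,y)\}.
\]
The maximum exists because $v(y)\le f(x)+d(x,y)$. The function $v^L$ is $L$-Lipschitz, and $v\le v^L\le f$.

We claim that $v^L$ is psh. Let $x(\zeta)$ be a holomorphic disc. It suffices to find a smooth lower support for $v^L(x(\zeta))$ at $\zeta=0$ with nonnegative Laplacian there. Let $y_0$ be a maximum point for $x(0)$. If $y_0=x(0)$, use $v(x(\zeta))$.

Otherwise let $\gamma$ be a minimal geodesic from $x(0)$ to $y_0$, and let $E$ be the parallel field along $\gamma$ with initial value $\partial x/\partial\operatorname{Re}\zeta$. Choose a holomorphic disc $y(\zeta)$ through $y_0$ with $\partial y/\partial\operatorname{Re}\zeta=E$ at $0$. Join $x(\zeta)$ to $y(\zeta)$ by a smooth family of paths with variation fields $E$ and $JE$, and let $\ell(\zeta)$ be their length. Add the second variation formulas for $E$ and $JE$. The endpoint terms cancel, because holomorphic discs are harmonic maps. Thus
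\[
\Delta_\zeta\ell(0)=-\int_\gamma\bigl(\operatorname{Rm}(E,\dot\gamma,\dot\gamma,E)+\operatorname{Rm}(JE,\dot\gamma,\dot\gamma,JE)\bigr)\le0,
\]
since the integrand is a bisectional curvature. So $v(y(\zeta))-L\ell(\zeta)$ is the required support.

It follows that, for each $L>1$, $u$ is a supremum of $L$-Lipschitz psh functions. Hence it is $1$-Lipschitz and psh.

A point of $\{u<f\}$ lies in a coordinate ball $D$ with $\max_{\bar D}u<\min_{\bar D}f$. Replace $u$ in $D$ by the continuous solution of $(dd^c\tilde u)^n=0$ with the same boundary values \cite{BT}. The result is a competitor that is at least $u$, so it equals $u$.
\end{proof}

\begin{proposition}\label{prop:weight}
There is a nonconstant $1$-Lipschitz psh function $u\geq0$ with $u(o)=0$ such that $(dd^cu)^n$ is supported in $\bar B(o,2)$. In particular $M:=\int_X(dd^cu)^n$ is finite.
\end{proposition}

\begin{proof}
Fix $R>2$. For $\lambda\geq0$ let $u_\lambda$ be the envelope of
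\[
f_\lambda=\min\{(r-1)_+,\ \lambda+(r-R)_+\},
\]
and put $a(\lambda)=\max_{\bar B(o,2)}u_\lambda$. The function $a$ is $1$-Lipschitz and $a(0)=0$. We have $f_{R-1}=(r-1)_+$. If $b$ is the Busemann function of a ray from $o$, then $(b-1)_+$ is a competitor for this obstacle, so $a(R-1)=1$. Choose $\lambda>0$ with $a(\lambda)=1/2$.

For $r\geq2$ the Lipschitz bound gives $u_\lambda\le\frac12+(r-2)<r-1$. On $B(o,R)$ we have $u_\lambda\le\lambda$ and $u_\lambda(o)=0$, so $u_\lambda<\lambda$ by the maximum principle. Therefore $u_\lambda<f_\lambda$, and $(dd^cu_\lambda)^n=0$, on $\{2<r<R\}$. Let $u$ be a locally uniform subsequential limit as $R\to\infty$. It is nonconstant because $u(o)=0$ and $\max_{\bar B(o,2)}u=1/2$.
\end{proof}

The next lemma is the B\'ezout estimate of \cite{DPS2}, in a form that also applies to the forms $\theta_T$. The induction is modelled on the one given there.

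\begin{lemma}\label{lem:bezout}
Let $\varphi$ be a Lipschitz psh function. Let $G:X\to[-\infty,\infty)$ be such that $e^G$ is continuous, $G$ is smooth on $X'=\{G>-\infty\}$, and $\Theta=dd^cG\geq0$ on $X'$. If $N=\int_Xe^{G-\varphi}\omega^n$ is finite, then
\[
\int_{X'}\Theta^n\le\int_X(dd^c\varphi)^n.
\]
\end{lemma}

\begin{proof}
Suppose first that $\varphi$ is smooth. Constants depend only on $n$ and the Lipschitz constant of $\varphi$. Put
\[
g=G-\varphi,\qquad \alpha=dd^c\varphi,\qquad \Gamma=\omega+\Theta+\alpha,\qquad E_a=\{g>-a\}.
\]
For $0\le j\le n-1$ let $S_j=\Gamma^j\wedge\omega^{n-1-j}$, and define
\[
A_j(a)=\int_{E_a}e^g\,\omega\wedge S_j,\qquad
D_j(a)=\int_{E_a}e^g\,(\Gamma+dg\wedge d^cg)\wedge S_j .
\]

Let $h(g)=e^g\eta(g)$, where $\eta$ is smooth, vanishes for $g\le-a-1$, equals $1$ for $g\geq-a$, and satisfies $0\le\eta'\le2$. Then $0\le h\le h'\le3e^g$, and $h'=0$ outside $E_{a+1}$. Let $\chi$ be a compactly supported cut-off with $0\le\chi\le1$ and $|\nabla\chi|\le1$. The function $\chi^2h$ has compact support in $X'$, and $\Theta+\alpha=dd^c(g+2\varphi)$. Integration by parts gives
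\begin{multline*}
\int\chi^2\bigl(h(\Theta+\alpha)+h'\,dg\wedge d^cg\bigr)\wedge S_j\\
=-2\int\chi^2h'\,dg\wedge d^c\varphi\wedge S_j-2\int\chi h\,d\chi\wedge d^c(g+2\varphi)\wedge S_j .
\end{multline*}
By Cauchy--Schwarz, the right side is at most
\[
\tfrac12\int\chi^2h'\,dg\wedge d^cg\wedge S_j+CA_j(a+1).
\]
Absorbing the first term and letting $\chi\uparrow1$ yields $D_j(a)\le CA_j(a+1)$. We also have $A_0\le N$, and $A_{j+1}\le D_j$ for $j<n-1$. By induction,
\begin{equation}\label{eq:D}
D_{n-1}(a)\le CN\qquad\text{for all }a.
\end{equation}

Now let $\sigma$ be smooth and convex, with $\sigma=0$ on $(-\infty,-a-1]$ and $\sigma'=1$ on $[-a,\infty)$. The function $v=\varphi+\sigma(g)$ is smooth on $X$, and
\[
dd^cv=\beta+\sigma''dg\wedge d^cg,\qquad \beta=(1-\sigma')\alpha+\sigma'\Theta.
\]
So $v$ is psh, $dd^cv=\Theta$ on $E_a$, and $0\le\beta\le\Gamma$ on $X'$. Since $d^cg\wedge dg\wedge d^cg=0$, Stokes' theorem gives
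\[
\int\chi\bigl((dd^cv)^n-\alpha^n\bigr)=-\int\sigma'\,d\chi\wedge d^cg\wedge\sum_{i=0}^{n-1}\beta^i\wedge\alpha^{n-1-i}.
\]
The right side is at most $C\|\nabla\chi\|_\infty\int_{E_{a+1}}(\omega+dg\wedge d^cg)\wedge\Gamma^{n-1}$. By \eqref{eq:D},
\begin{equation}\label{eq:local}
\int_{E_a}\chi\,\Theta^n\le\int\chi\,\alpha^n+Ce^aN\|\nabla\chi\|_\infty .
\end{equation}

For general $\varphi$, apply \eqref{eq:local} to $P_t\varphi$, with $t$ so small that $P_t\varphi$ is psh and $|P_t\varphi-\varphi|\le1$. This changes $N$ by at most a factor $e$, and the new set $E_a$ contains $\{G-\varphi>1-a\}$. Let $t\to0$, then $\chi\uparrow1$ with $\|\nabla\chi\|_\infty\to0$, and finally $a\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:top}]
By Lemma \ref{lem:red} we may assume that $X$ is irreducible. Let $u$ be as in Proposition \ref{prop:weight}. It is nonconstant and attains its minimum, so it is not pluriharmonic. Hence $dd^cP_tu\not\equiv0$ for small $t$. By Theorem \ref{thm:NT} and irreducibility, $P_tu$ is strictly psh. As $P_tu-u$ is bounded, Lemma \ref{lem:L2} provides $q>0$ and a nonzero holomorphic $n$-form $s$ with
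\begin{equation}\label{eq:s}
\int_X|s|^2e^{-qu}\omega^n<\infty .
\end{equation}
Off the zero set of $s$, which has measure zero, $dd^c\log|s|^2=\Ric$. Lemma \ref{lem:bezout} with $G=\log|s|^2$ and $\varphi=qu$ gives $\int_X\Ric^n\le q^nM$.
\end{proof}

\section{Proof of Theorems \ref{thm:all} and \ref{thm:crit}}

Let $X$ be noncompact and irreducible, with an admissible flow $\omega_t$. We keep $u$, $M$, $q$ and $s$ from Section \ref{sec:top}. By (i), $\omega_t$ is nonincreasing in $t$ and $\rho_t$ is nondecreasing. For $T>0$ put
\[
\theta_T=\frac{\omega-\omega_T}T=\frac1T\int_0^T\Ric(\omega_t)\,dt,\qquad F_T=\frac1T\int_0^T\rho_t\,dt .
\]
Then
\begin{equation}\label{eq:theta}
0\le\theta_T\le\omega/T,\qquad\theta_T=\Ric+dd^cF_T,\qquad0\le F_T\le\rho_T .
\end{equation}

\subsection{A mass bound independent of time}

\begin{proposition}\label{prop:mass}
For every $T>0$, $\int_X(\Ric+\theta_T)^n\le(2q)^nM$.
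\end{proposition}

\begin{proof}
Let $G=\log|s|^2+F_T$. It is psh, with $dd^cG=\theta_T$ where $s\neq0$. We will show that $e^{G-qu}$ is integrable. The smaller function $\log|s|^2+F_T/2$ has complex Hessian $(\Ric+\theta_T)/2$, so Lemma \ref{lem:bezout} then gives the result. In this proof constants may depend on $T$.

The mean value inequality for $|s|^2$, together with \eqref{eq:s}, gives $\log|s|^2\le C(1+r)$. By (ii), the mean of the subharmonic function $G_+$ over $B(o,R)$ is $O(R)$. Hence $G\le C(1+r)$.

Next we use a lower bound for the Laplacian in terms of the volume loss, an idea that goes back to Shi \cite{Shi}. Where $F_T\geq1$ we have $\rho_T\geq1$, so some eigenvalue of $\omega_T$ with respect to $\omega$ is at most $e^{-1/n}$. All the eigenvalues are at most $1$, so at such points
\[
\tr_\omega\theta_T\geq(1-e^{-1/n})/T=:4n\varepsilon .
\]
Fix $x\in X$. The function $G-\varepsilon d(x,\cdot)^2$ attains its maximum at a point $y$, and $s(y)\neq0$. By \eqref{eq:comp}, $\tr_\omega\theta_T(y)=\Delta G(y)\le2n\varepsilon$. Thus $F_T(y)<1$. Writing $d=d(x,y)$, we get
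\[
e^{G(x)}\le e^{1-\varepsilon d^2}|s(y)|^2 .
\]
The mean value inequality on $B(y,1)$, volume comparison and the Lipschitz bound for $u$ now give
\begin{align*}
e^{G(x)-qu(x)}&\le\frac{C(1+d)^{2n}e^{qd-\varepsilon d^2}}{V(x)}\int_{B(y,1)}|s|^2e^{-qu}\omega^n\\
&\le\frac C{V(x)}\int_Xe^{-d(x,\cdot)}|s|^2e^{-qu}\omega^n .
\end{align*}
By volume comparison, $\int_Xe^{-d(x,z)}V(x)^{-1}\omega^n(x)\le C(n)$ for every $z$. Integrating in $x$ and using \eqref{eq:s} finishes the proof.
\end{proof}

\subsection{Shrinking in all directions}

Define
\[
W_T=\frac1T\int_0^T\log\tr_\omega\omega_t\,dt,\qquad m_T(R)=\max_{\bar B(o,R)}W_T .
\]
Since $\omega_t$ is nonincreasing,
\begin{equation}\label{eq:W}
\log\tr_\omega\omega_T\le W_T\le\log n .
\end{equation}
Let $\kappa(x)\geq0$ be the minimum of the bisectional curvature $R(v,\bar v,w,\bar w)$ of $\omega$ over unit vectors $v,w\in T^{1,0}_xX$.

\begin{lemma}\label{lem:W}
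We have $dd^cW_T\geq(\kappa-1/T)\,\omega$. Moreover, there are $R_0<R_1$ and $c>0$ such that $m_T(R_1)-m_T(R_0)\geq c$ for all large $T$.
\end{lemma}

\begin{proof}
Let $h$ be the endomorphism representing $\omega_t$ with respect to $\omega$. Put $f=\log\tr h$ and $H=e^{-f}h$. Let $R^t$ be the curvature of $\omega_t$. In an $\omega$-unitary frame $e_k$ with $he_k=h_ke_k$, the Aubin--Yau computation gives, for every $(1,0)$-vector $e$,
\begin{multline*}
(dd^c\tr h)(e,\bar e)=\sum_kh_kR(e,\bar e,e_k,\bar e_k)-\sum_kR^t(e,\bar e,e_k,\bar e_k)\\
+\tr\bigl(\nabla_eh\,h^{-1}(\nabla_eh)^*\bigr).
\end{multline*}
By (i), $R^t(e,\bar e,e_k,\bar e_k)\le h_k\Ric(\omega_t)(e,\bar e)$. Because $\tr\nabla_eH=0$ and $H^{-1}\geq\mathrm{Id}$, the last term is at least $e^f(|\nabla_eH|^2+|\partial_ef|^2)$. Therefore
\begin{equation}\label{eq:AY}
(dd^cf)(e,\bar e)\geq\sum_kH_kR(e,\bar e,e_k,\bar e_k)+|\nabla_eH|^2-\Ric(\omega_t)(e,\bar e).
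\end{equation}
Averaging over $t\in[0,T]$ and using \eqref{eq:theta} proves the first assertion.

We claim that there are $R_0,\delta>0$ such that
\[
\int_{B(o,R_0)}\bigl(\langle\Ric,H\rangle+|\nabla^{1,0}H|^2\bigr)\omega^n\geq\delta
\]
for every smooth Hermitian endomorphism $H\geq0$ of trace one. If not, Rellich's theorem on larger and larger balls produces a parallel such $H$ on $X$ with $\langle\Ric,H\rangle=0$. Irreducibility forces $H=\mathrm{Id}/n$, and then $\Ric\equiv0$, a contradiction.

Taking the trace of \eqref{eq:AY} and averaging in $t$ now gives $\Delta W_T\geq\mu_T-n/T$, where $\mu_T\geq0$ and $\int_{B(o,R_0)}\mu_T\,\omega^n\geq\delta$. Choose a smooth connected domain $D$ with $\bar B(o,R_0)\subset D\Subset B(o,R_1)$. Its Green function has a positive lower bound on $\bar B(o,R_0)\times\bar B(o,R_0)$. Green's representation formula yields $m_T(R_0)\le m_T(R_1)-2c+C/T$, with $c,C>0$ independent of $T$.
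\end{proof}

The following is the three circle argument of \cite{Liu1} with an error term.

\begin{lemma}\label{lem:three}
Let $0<R_0<L$ and $b\geq L^2/T$, and put $\Psi(R)=\log R^2-R^2/L^2$. If the inequality
\[
m_T(R)\le m_T(R_0)+b\bigl(\Psi(R)-\Psi(R_0)\bigr)
\]
holds for $R=L$, then it holds for all $R\in[R_0,L]$.
\end{lemma}

\begin{proof}
The function $\Psi$ is increasing on $(0,L]$. Its second derivative with respect to $\log R^2$ is $-R^2/L^2$. For the radial unit vector $e$ we have $|\partial_e\log r^2|^2=2/r^2$. So \eqref{eq:comp} gives
\[
\bigl(dd^c\,b\Psi(r)\bigr)(e,\bar e)\le-2b/L^2\le-2/T
\]
in the barrier sense on $\{R_0<r<L\}$. Since $dd^cW_T\geq-\omega/T$, the function $W_T-b\Psi(r)$ has no local maximum there. Its maximum over the closed annulus is thus attained where $r=R_0$ or $r=L$. The claim follows because $\Psi$ is increasing.
\end{proof}

Say that $b>0$ is a \emph{growth rate} if there are $R_0<R_1$ such that
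\[
m_T(R_1)-m_T(R_0)>2b\log(R_1/R_0)\qquad\text{for all large }T.
\]
By Lemma \ref{lem:W}, a growth rate exists.

\begin{proposition}\label{prop:shrink}
Let $b$ be a growth rate and put $\gamma=b\,e^{-1}(2n)^{-1/b}$. For all large $T$ we have $\omega_T\le\omega/2$ on $B(o,\sqrt{\gamma T})$.
\end{proposition}

\begin{proof}
Take $L^2=bT>R_1^2$ and set
\[
b'=\frac{m_T(L)-m_T(R_0)}{\Psi(L)-\Psi(R_0)}.
\]
If $b'\le b$, Lemma \ref{lem:three} gives $m_T(R_1)-m_T(R_0)\le2b\log(R_1/R_0)$, which is false for large $T$. So $b'>b$, and the lemma applies with $b'$. With \eqref{eq:W} it gives, for $R_0\le R\le L$,
\[
m_T(R)\le m_T(L)-b'\bigl(\Psi(L)-\Psi(R)\bigr)\le\log n-b\Bigl(\log\frac{L^2}{R^2}-1\Bigr).
\]
For $R^2=\gamma T$ the right side equals $-\log2$. By \eqref{eq:W}, $\tr_\omega\omega_T\le1/2$ on $B(o,R)$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
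By Lemma \ref{lem:red} we may work in the setting of this section. Let $b$ be a growth rate. For large $R$, take $T=R^2/\gamma$. Proposition \ref{prop:shrink} gives $\theta_T\geq\gamma\omega/2R^2$ on $B(o,R)$. By Proposition \ref{prop:mass},
\begin{equation}\label{eq:final}
\sum_{k=1}^n\binom nk\Bigl(\frac\gamma2\Bigr)^{n-k}I_k(R)\le\int_{B(o,R)}(\Ric+\theta_T)^n\le(2q)^nM.
\end{equation}
All the terms on the left are nonnegative, so each $I_k$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Here $X$ is irreducible and carries an admissible flow by Theorem \ref{thm:flow}. So \eqref{eq:final} applies and gives boundedness. If every $b>0$ is a growth rate, then $\gamma$ can be taken arbitrarily large in \eqref{eq:final}, and $I_k(R)\to0$ for $k<n$.

Suppose that some $b$ is not a growth rate. We show that $X$ has maximal volume growth. For each integer $j\geq3$ there is $T_j\geq j^2$ with $m_{T_j}(j)-m_{T_j}(1)\le2b\log j$. Apply Lemma \ref{lem:three} with $R_0=1$, $L=j$ and the constant $2b+1$. It gives
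\[
W_{T_j}-m_{T_j}(1)\le(4b+2)\log(1+r)\qquad\text{on }B(o,j).
\]
These functions have maximum $0$ on $\bar B(o,1)$, and their complex Hessians are at least $(\kappa-1/T_j)\omega$. A subsequence therefore converges in $L^1_{\rm loc}$ to a psh function $W$ with $dd^cW\geq\kappa\omega$ and $W\le(4b+2)\log(1+r)$.

Since $\kappa>0$, Lemma \ref{lem:L2} provides a nonconstant holomorphic function that is square integrable against a negative power of $1+r$. By the mean value inequality it has polynomial growth. Theorem \ref{thm:Liu} completes the proof.
\end{proof}

\section{Proof of Proposition \ref{prop:ex}}

Let $\mathbb R$ act on flat $\C^n\times\C$ by $t\cdot(z,w)=((e^{\sqrt{-1}\lambda_jt}z_j)_j,\,w+t)$. Put $\ell=\sum\lambda_j|z_j|^2$ and $\Lambda=\sum\lambda_j$. The convex hypersurface $P=\{2\operatorname{Im}w=\ell\}$ is a level set of the moment map. The K\"ahler quotient $X=P/\mathbb R$ is complete, and it has nonnegative sectional curvature by the formulas of Gauss and O'Neill.

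Each complexified orbit meets $P$ in exactly one real orbit. So the invariant functions $\zeta_j=z_je^{-\sqrt{-1}\lambda_jw}$ identify $X$ with $\C^n$. On $P$ we have $|\zeta_j|^2=|z_j|^2e^{\lambda_j\ell}$. The quotient norm of $d\zeta_1\wedge\dots\wedge d\zeta_n$ equals its ambient norm along $P$. Hence $\Ric=dd^c\psi$, where
\[
\psi=\log|d\zeta_1\wedge\dots\wedge d\zeta_n|^2=\Lambda\ell+\log\Bigl(1+\sum\lambda_j^2|z_j|^2\Bigr).
\]

Let $p=\max\{0,\lambda_1^{-1}\log|\zeta_1|^2,\dots,\lambda_n^{-1}\log|\zeta_n|^2\}$. Then $p=\ell+O(\log\ell)$ as $\ell\to\infty$, so $\psi/p\to\Lambda$ at infinity. Both functions are psh exhaustions of $\C^n$, and the comparison principle gives
\[
\int\Ric^n=\Lambda^n\int(dd^cp)^n=\frac{(2\pi)^n\Lambda^n}{\lambda_1\cdots\lambda_n}.
\]
For $n\geq2$ this is unbounded as the $\lambda_j$ vary. Finally, let $Y$ be such an example of dimension $k\geq2$. On $Y\times\C^{n-k}$, $I_k(R)$ converges to $c(n,k)\int_Y\Ric^k$ with $c(n,k)>0$. \qed

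\end{document}
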